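\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\title{Zeros of a non-Gaussian power series:\\
a conformally invariant Coulomb gas\\ for every $0<\beta<4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\UU}{\mathbb U}
\newcommand{\R}{\mathbb R}
\newcommand{\ev}{\mathbf E}
\newcommand{\OO}{\mathcal O}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\WW}{\mathcal W}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\db}{\bar\partial}

\begin{document}
\maketitle

\begin{abstract}
The zeros of the i.i.d.\ Gaussian power series form a conformally invariant Coulomb gas at inverse temperature $\beta=2$. We show that this gas belongs to an exactly solvable family. For every $0<\beta<4$ we construct a random analytic function $f_\beta$ in the unit disk whose zeros form a conformally invariant Coulomb gas at inverse temperature $\beta$, with no background charge. For $\beta\ge4$ there is no such function. We compute all the mixed moments of $f_\beta$, and we show that the renormalized product of the moduli of its zeros is a power of a biased stable variable of index $\beta/4$. The formulas come from a null-vector equation, which we derive by integrating by parts over the moduli space of hyperbolic surfaces of large genus.
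\end{abstract}

\section{Introduction}

Let $f_\UU(z)=\sum_{n\ge0}a_nz^n$, where the $a_n$ are independent standard complex Gaussians. The zeros of $f_\UU$ in the unit disk $\UU$ have a M\"obius invariant law, and \citet{pv} proved that they form the determinantal process with the Bergman kernel. Their proof passes through the following expression for the joint intensity:
\begin{equation}\label{pvform}
p(z_1,\dots,z_n)=\pi^{-n}\det(A)\;\ev|f_\UU(z_1)\cdots f_\UU(z_n)|^2 .
\end{equation}
Here $A_{jk}=(1-z_j\bar z_k)^{-1}$, so that
\begin{equation}\label{cauchy}
\det(A)=\frac{\prod_{j<k}|z_j-z_k|^2}{\prod_{j,k}(1-z_j\bar z_k)} .
\end{equation}
This is the Boltzmann weight, at inverse temperature $\beta=2$, of $n$ unit charges in a disk with a conducting boundary. The zeros are thus a Coulomb gas which is both conformally invariant and exactly solvable.

Does any of this survive at other temperatures? On the line, the determinantal sine process belongs to an explicit family indexed by $\beta$, see \citet{vv}. In two dimensions, exact descriptions of an infinite gas have relied on the determinants available at $\beta=2$. We show that conformal invariance and exact solvability both persist throughout the interval $0<\beta<4$. We use the notation
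$$
\theta=\frac\beta4,\qquad \rho=\frac{4-\beta}{\beta},\qquad T_w(z)=\frac{z-w}{1-\bar wz},
$$
and write $dz$ for Lebesgue area measure.

\begin{theorem}\label{main}
Let $0<\beta<4$. There is a random analytic function $f=f_\beta$ in $\UU$, with $\ev|f(0)|^2=1$ and with zero set $Z$, that has the following properties.
\begin{description}
\item{\bf(i)} For every M\"obius map $\phi$ of $\UU$ and every real $t$, the function $e^{it}(\phi')^{\rho/2}\,(f\circ\phi)$ has the same law as $f$.
\item{\bf(ii)} There is $c>0$ such that for all measurable $\Phi\ge0$,
\begin{equation}\label{gnz}
\ev\sum_{w\in Z}\Phi(w,f)=c\int_\UU\ev\Big[\Phi(w,T_w\cdot f)\,|f(w)|^\beta\Big]\frac{dw}{(1-|w|^2)^{\beta/2}} .
\end{equation}
\end{description}
Consequently, the joint intensity of $Z$ is
\begin{equation}\label{joint}
p(z_1,\dots,z_n)=c^n\det(A)^{\beta/2}\;\ev|f(z_1)\cdots f(z_n)|^\beta .
\end{equation}
For $\beta\ge4$, no random analytic function $f\not\equiv0$ satisfying {\rm(ii)} has a M\"obius invariant zero set of finite intensity.
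\end{theorem}

Our main result is that this gas can be solved. Define, for $q>-1$,
\begin{equation}\label{Mdef}
M(q)=\kappa^q\,\frac{\Gamma(2-\theta)\,\Gamma\big((q+1)/\theta\big)}{\Gamma(1/\theta)\,\Gamma(q+2-\theta)},
\qquad \kappa=\frac{(2-\theta)\Gamma(1/\theta)}{\Gamma(2/\theta)} .
\end{equation}

\begin{theorem}\label{exact}
For every $0<\beta<4$, the function $f_\beta$ constructed in the proof of Theorem \ref{main} satisfies the following.
\begin{description}
\item{\bf(i)} $\ev|f_\beta(0)|^{2q}=M(q)$ for all $q>-1$. Equivalently, the law of $\kappa\,|f_\beta(0)|^{-2}$ is that of a standard positive $\theta$-stable variable $S$, biased by $S^{\theta-1}$. The constant in \eqref{gnz} is $c=\rho/(\pi M(\beta/2))$.
\item{\bf(ii)} Let $\omega_1,\dots,\omega_n$ be random points on the unit circle, with joint density proportional to
$\prod_{j<k}|\omega_j-\omega_k|^{8/\beta}\prod_j|1-\omega_j|^{2\rho}$.
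Then for all $z_j,w_j\in\UU$,
\begin{multline}\label{moments}
\ev\prod_{j=1}^nf_\beta(z_j)\overline{f_\beta(w_j)}
=M(n)\,\frac{\prod_{j,k}(1-z_j\bar w_k)^{4/\beta}}{\prod_j(1-z_j)^\rho(1-\bar w_j)^\rho}\\
\times\ev\prod_{j,k}(1-z_j\bar\omega_k)^{-4/\beta}(1-\bar w_j\omega_k)^{-4/\beta}.
\end{multline}
\end{description}
\end{theorem}

Powers in \eqref{moments} are principal branches. Moments with unequal numbers of factors $f_\beta$ and $\overline{f_\beta}$ vanish, by Theorem \ref{main}(i).

\begin{corollary}\label{cor}
\begin{description}
\item{\bf(i)} For $4/3\le\beta<4$, the moments \eqref{moments} determine the law of $f_\beta$.
\item{\bf(ii)} The function $f_2$ has the law of $f_\UU$.
\item{\bf(iii)} The zeros of $f_\beta$ have intensity $\rho/[\pi(1-|z|^2)^2]$. As $z_1,\dots,z_n\to0$,
$$
p(z_1,\dots,z_n)\sim\Big(\frac\rho\pi\Big)^n\frac{M(n\beta/2)}{M(\beta/2)^n}\prod_{j<k}|z_j-z_k|^\beta .
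$$
\end{description}
\end{corollary}

\subsection{The Coulomb gas in a general domain}
Identity \eqref{gnz} is the Gibbs property in the integral form of \citet{nz}. To see its meaning, let $\Lambda$ be an open set with compact closure in $\UU$, and put $f_{\rm out}=f/\prod_{w\in Z\cap\Lambda}T_w$. Iterating \eqref{gnz} shows that given $f_{\rm out}$, the zeros $z_1,\dots,z_n$ in $\Lambda$ have density proportional to
$$
c^n\det(A)^{\beta/2}\prod_j|f_{\rm out}(z_j)|^\beta
$$
with respect to the unit Poisson process. This is a grand canonical Coulomb gas whose external potential $-\log|f_{\rm out}|$ is harmonic in $\Lambda$. In this sense there is no background charge.

If $\Psi$ maps a domain $D$ conformally onto $\UU$, then the law of $(\Psi')^{\rho/2}(f_\beta\circ\Psi)$ does not depend on the choice of $\Psi$. By a change of variables this function satisfies \eqref{gnz} in $D$ with the same $c$. There $T_w$ is replaced by a Riemann map vanishing at $w$, and $1-|w|^2$ by the conformal radius of $D$ at $w$.

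\subsection{Recovering $|f_\beta|$ from the gas}
The function $|f_\beta|$ carries no randomness beyond its zeros.

\begin{theorem}\label{rec}
With convergence in probability,
$$
|f_\beta(0)|=e^{M'(0)/2}\,\lim_{r\uparrow1}\;(1-r^2)^{-\rho/2}\prod_{w\in Z,\ |w|<r}\frac{|w|}r .
$$
Hence $Z$ determines $f_\beta$ up to a unimodular factor.
\end{theorem}

So Theorem \ref{exact} is a statement about the gas itself. Part (i) gives the exact law of its electrostatic potential at a point.

\subsection{The null-vector equation}
All the results above are deduced from the following proposition. We write $\partial_j=\partial/\partial x_j$ and $\db_j=\partial/\partial\bar x_j$.

\begin{proposition}\label{key}
Let $0<\beta<4$. There is a random analytic function $f$ in $\UU$ satisfying {\rm(i)} and {\rm(ii)} of Theorem \ref{main}, such that $\log|f(0)|$ is square integrable, $\sup_K|f|$ has all positive moments for every compact $K\subset\UU$, and the following holds. Let $q_1=1$, let $q_2,\dots,q_n\ge1$ be real, and put $F(x)=\ev\prod_j|f(x_j)|^{2q_j}$. Then at all distinct $x_1,\dots,x_n$ with $x_1=0$,
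\begin{equation}\label{null}
\theta\,\partial_1^2F+\sum_{j=2}^n\Big[q_j\Big(\bar x_j-\frac1{x_j}\Big)\partial_1+\frac1{x_j}\partial_j-\bar x_j^3\,\db_j-2\rho q_j\bar x_j^2\Big]F=0 .
\end{equation}
\end{proposition}

Formally, \eqref{null} comes from moving all the zeros along the vector field $z^{-1}\partial-\bar z^3\db$ and integrating by parts. The obstacle is that this field does not vanish on the unit circle. A fixed fraction of every bounded region of the hyperbolic plane lies near its boundary, so a cutoff leaves a term that has no evident reason to be small. We therefore put the gas on a closed hyperbolic surface with no short closed geodesics. There is then no boundary, but the vector field deforms the surface. So we make the surface random, and integrate by parts in moduli space as well.

Sections \ref{s.prelim}--\ref{s.moments} derive the theorems from Proposition \ref{key}. The proposition is proved in Sections \ref{s.gas}--\ref{s.limit}.

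\medskip
\noindent{\bf Remarks on the literature.}
At $\beta=2$, the hyperbolic Coulomb gas of any density was solved by \citet{jt}. It was realized as a zero set by \citet{kr} for integer densities, and by \citet{fghz} in general. The matrix models of \citet{kk} deform the finite version of the Peres--Vir\'ag process in another direction, in which the repulsion stays quadratic. In the Euclidean plane, \citet{bl} recently proved exponential decay of correlations and the existence of an infinite-volume limit for $\beta\le2$. We know of no earlier infinite two-dimensional Coulomb gas whose law has been computed for an interval of values of $\beta$.

Several of our tools are borrowed. Equation \eqref{null} is a form of the equation of \citet{bpz}; when all $q_j=1$ it becomes the equation for partition functions of multiple SLE$_\beta$. Its integral solutions are due to \citet{df}, see also \citet{dub}. Extracting a shift relation from a hypergeometric equation is the method of \citet{tes}, which \citet{krv} made rigorous for Liouville theory. \citet{zz} applied it in the hyperbolic plane at central charge at least $25$, and \eqref{Mdef} is a counterpart of their one-point function at central charge below $1$. For Ward identities of planar Coulomb gases see \citet{ahm}.

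We do not prove that the law of $f_\beta$ is independent of the choices in the construction when $\beta<4/3$; the theorems hold for every choice. Nor do we prove that properties (i) and (ii) of Theorem \ref{main} alone imply \eqref{null}.

\section{Conformal invariance and the Gibbs property}\label{s.prelim}

\noindent{\bf Hyperbolic notation.}
Let $d$ be the distance of curvature $-1$ in $\UU$, with balls $B(z,r)$. Put
$$
d\sigma=\frac{dz}{\pi(1-|z|^2)^2},\qquad \Delta=(1-|z|^2)^2\partial\db,\qquad G(z,w)=-\log|T_w(z)|^2 .
$$
A closed hyperbolic surface of genus $g$ has $\sigma$-measure $g-1$. We identify a function $v$ with the measure $v\,d\sigma$, and a point configuration with its counting measure. Thus $\Delta G(\cdot,w)=-\delta_w$.

\medskip
\noindent{\bf The potential.}
To an analytic function $f$ with zeros $Z$ we associate
\begin{equation}\label{udef}
u=\log|f|^2+\rho\log(1-|z|^2),\qquad\text{so that}\qquad\Delta u=Z-\rho .
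\end{equation}
Conversely, a solution of $\Delta u=Z-\rho$ determines $f$ up to a constant phase, which we always take to be uniform and independent of $u$. Note that $\theta\rho=1-\theta$. Properties (i) and (ii) of Theorem \ref{main} say that the law of $u$ is M\"obius invariant, and that
\begin{equation}\label{gnzu}
\ev\sum_{w\in Z}\Phi(w,u)=\pi c\int\ev\Big[\Phi\big(w,u-G(\cdot,w)\big)\,e^{2\theta u(w)}\Big]d\sigma(w).
\end{equation}

\medskip
\noindent{\bf Mixing.}
By the theorem of \citet{hm}, the matrix coefficients of a unitary representation of $PSL_2(\R)$ without invariant vectors vanish at infinity. We use it in the following form.

\begin{fact}\label{mixing}
Suppose that $u$ has a M\"obius invariant law, and let $\mathcal I$ be its invariant $\sigma$-field. If $\chi(u(0))\in L^2$, then $\chi(u(x))\to\ev[\chi(u(0))\mid\mathcal I]$ weakly in $L^2$ as $|x|\to1$. The averages of $\chi(u)$ over the circles $|x|=r$ converge to the same limit in norm.
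\end{fact}

The second statement follows from the first by expanding the square of the norm.

\begin{proof}[Proof of Theorem \ref{main}]
Take $f$ from Proposition \ref{key} and multiply it by a constant so that $\ev|f(0)|^2=1$. This changes only the value of $c$. Applying \eqref{gnz} $n$ times gives \eqref{joint}, because by \eqref{cauchy}
$$
\det(A)=\prod_j(1-|z_j|^2)^{-1}\prod_{j<k}|T_{z_j}(z_k)|^2 .
$$
Now let $\beta\ge4$. If \eqref{gnz} holds and the intensity is invariant and finite, then $\ev|f(z)|^\beta=a(1-|z|^2)^{\beta/2-2}$ a.e., with $a>0$. The left side has a nonnegative Laplacian, which excludes $\beta>4$. If $\beta=4$, its Laplacian vanishes, so $f$ is a.s.\ constant. Then $f$ has no zeros, contrary to \eqref{gnz}.
\end{proof}

In the next two sections $f=f_\beta$ is the normalized function just chosen.

\section{The distribution of $f_\beta(0)$}\label{s.one}

Here we prove Theorem \ref{exact}(i) and Theorem \ref{rec}. We do not know in advance that $u$ is ergodic, so we work with the conditional moments
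$$
M^*(q)=\ev[e^{qu(0)}\mid\mathcal I].
$$
Let $J\ge0$ be $\mathcal I$-measurable with all moments finite. Call $J$ {\bf good} if \eqref{null} holds, for all $n$ and all allowed exponents, with $F=\ev[J\prod_j|f(x_j)|^{2q_j}]$. The constant $1$ is good.

\begin{lemma}\label{good}
If $J$ is good and $q\ge1$, then $JM^*(q)$ is good.
\end{lemma}

\begin{proof}
Apply \eqref{null} with one additional point $x$ of exponent $q$, and write $F=(1-|x|^2)^{-\rho q}\widetilde F$. In the resulting equation for $\widetilde F$, the terms that belong to $x$ are
\begin{equation}\label{far}
q\Big(\bar x-\frac1x\Big)\partial_1\widetilde F+\rho q\,\frac{\bar x}x(1-|x|^2)\widetilde F+Y\widetilde F,
\qquad Y=\frac1x\partial_x-\bar x^3\db_x .
\end{equation}
Let $|x|\to1$. By Fact \ref{mixing}, $\widetilde F$ and those of its derivatives in the other variables that occur in \eqref{null} tend to the corresponding quantities for $JM^*(q)$. The first two terms of \eqref{far} tend to $0$.

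To dispose of the third, average the equation over $x$ with a smooth radial probability density $\chi_\epsilon$ supported on $\epsilon<1-|x|<2\epsilon$, with $|\nabla\chi_\epsilon|=O(\epsilon^{-2})$. Since $Y|x|^2=(1-|x|^4)\bar x/x$, the Euclidean divergence of $\chi_\epsilon Y$ is bounded in $L^1$. Its integral is zero, and $\widetilde F$ tends to a limit that does not depend on $\arg x$. Hence $\int\chi_\epsilon\,Y\widetilde F=-\int\widetilde F\dv(\chi_\epsilon Y)\to0$.
\end{proof}

\begin{lemma}\label{hyper}
If $J$ is good and $q\ge1$, then
$$
\ev\big[Je^{u(x)+qu(0)}\big]=\ev[JM^*(q+1)]\;{}_2F_1\Big(-\rho,\frac q\theta;\frac{q+1}\theta;|x|^2\Big).
$$
\end{lemma}

\begin{proof}
The left side is a real analytic function $y(s)$ of $s=|x|^2\in[0,1)$. Take $n=2$ and $q_2=q$. By M\"obius invariance,
$$
F=(1-|x_1|^2)^{-\rho}(1-|x_2|^2)^{-\rho q}\,y\big(|T_{x_2}(x_1)|^2\big).
$$
At $x_1=0$, $x_2=x$, the first two $\partial_1$-derivatives of $|T_{x_2}(x_1)|^2$ are $-(1-s)\bar x$ and $-2(1-s)\bar x^2$. Substitute in \eqref{null} and divide by $(1-s)^{1-\rho q}\,\bar x/x$. The result is
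$$
\theta s(1-s)y''+\big[q+1-(q-1+2\theta)s\big]y'+\rho q\,y=0 .
$$
This is the hypergeometric equation with the stated parameters. Since $(q+1)/\theta>1$, the solutions that are bounded at $0$ are the multiples of ${}_2F_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}(i)]
By Gauss's formula, the value at $1$ of the hypergeometric function in Lemma \ref{hyper} is
$$
\frac{\Gamma((q+1)/\theta)\,\Gamma(2/\theta-1)}{\Gamma((q+2)/\theta-1)\,\Gamma(1/\theta)}=\frac{M(q)}{M(q+1)} .
$$
Put $I=M^*(1)$. Letting $|x|\to1$ and using Fact \ref{mixing}, we find that
$$
I\,M^*(q)-\frac{M(q)}{M(q+1)}\,M^*(q+1)
$$
is orthogonal to every good $J$. By Lemma \ref{good} it is itself a difference of good variables, so it vanishes a.s.

Define $M^*$ for all $q$ at once through a regular conditional distribution. Then a.s.\ the function $P(q)=\log[M^*(q)/(I^qM(q))]$ has period $1$ on $[1,\infty)$. As $\log M^*$ is convex, $P''(q)\ge-(\log M)''(q)$, and the right side tends to $0$ as $q\to\infty$. So $P$ is convex and periodic, hence constant. It is analytic for $q>0$ and $P(0+)=0$. Therefore
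\begin{equation}\label{Mstar}
M^*(q)=I^qM(q)\qquad\text{for all }q>0 .
\end{equation}

It remains to show that $I$ is deterministic. By Fact \ref{mixing} we may take $I$ to be the lower limit of the averages of $e^u$ over a fixed sequence of circles. This version is unchanged when $f$ is multiplied by $T_w$. So \eqref{gnzu} shows that given $I$, the intensity of $Z$ with respect to $\sigma$ is $\pi c\,I^{2\theta}M(2\theta)$. On the other hand $\ev[u(x)\mid I]$ does not depend on $x$, so by \eqref{udef} this intensity is $\rho$. Hence $I$ is constant, $I=\ev I=1$, and $\pi cM(2\theta)=\rho$.

Finally, if $\ev e^{-tS}=e^{-t^\theta}$, then $\ev S^{-r}=\Gamma(1+r/\theta)/\Gamma(1+r)$ for $r>-\theta$. Thus $M(q)=\kappa^q\,\ev S^{\theta-1-q}/\ev S^{\theta-1}$ for $q>-1$. A Mellin transform on an interval determines the law, and the claim follows.
\end{proof}

\noindent{\bf Remark.} There is an independent check on \eqref{Mdef}. As $q\downarrow-1$, the moment $M(q)$ is dominated by the event that a zero lies very near the origin. So \eqref{gnz} predicts a pole with residue $\rho M(2\theta-1)/M(2\theta)$. The function \eqref{Mdef} has exactly this residue, for every $\theta$.

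\begin{proof}[Proof of Theorem \ref{rec}]
Since $I=1$, \eqref{Mstar} gives $\ev[u(0)\mid\mathcal I]=M'(0)$. By Fact \ref{mixing}, the average $u_r$ of $u$ over $|z|=r$ tends to $M'(0)$ in $L^2$. Jensen's formula reads
$$
\log|f(0)|^2=u_r-\rho\log(1-r^2)+\sum_{w\in Z,\,|w|<r}\log\frac{|w|^2}{r^2},
$$
which proves the first claim. By Theorem \ref{main}(i), the same argument recovers $|f|$ on a countable dense set.
\end{proof}

\section{The moment formula}\label{s.moments}

To prove Theorem \ref{exact}(ii) we put \eqref{null} in a standard form, exhibit a solution, and show that there is only one. Let $\delta=3/\beta-1/2$. For functions of $\zeta_1,\dots,\zeta_{2n}$ define
$$
\mathcal D_k=\theta\,\partial_k^2+\sum_{l\ne k}\Big(\frac{\partial_l}{\zeta_l-\zeta_k}-\frac{\delta}{(\zeta_l-\zeta_k)^2}\Big).
$$
Transfer $f$ to the upper half-plane by the Cayley map, with weight $\rho/2$. For $z_j$ in the upper and $y_j$ in the lower half-plane, let
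$$
F(z,y)=\ev\prod_{j=1}^nf(z_j)\overline{f(\bar y_j)} .
$$
This function is holomorphic, symmetric in $z$ and in $y$, invariant under real translations, and homogeneous of degree $-n\rho$. We write $\zeta=(z,y)$.

\begin{lemma}\label{bpz}
Any local branch of $\Xi=F\cdot\det[(z_j-y_k)^{-1}]^{2/\beta}$ satisfies $\mathcal D_k\Xi=0$ for $1\le k\le2n$.
\end{lemma}

\begin{proof}
Regard $\Xi$ as a differential of weight $\rho/2+1/\beta=\delta$ in each of $2n$ points of the sphere. It is invariant under real M\"obius maps. Being holomorphic, it is annihilated by the diagonal action of every holomorphic vector field on the sphere. The $l$th summand of $\mathcal D_1$ is the Lie derivative in $\zeta_l$ along $(\zeta-\zeta_1)^{-1}\partial_\zeta$.

We first recall why the condition $\mathcal D_1\Xi=0$ does not depend on the M\"obius coordinate. This is clear for affine changes, so let $\zeta_1=0$ and $\zeta=\eta/(1-b\eta)$. Then
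$$
\zeta^{-1}\partial_\zeta=(\eta^{-1}-3b+3b^2\eta-b^3\eta^2)\,\partial_\eta .
$$
By invariance, the action of the polynomial part on the variables $l\ne1$ equals $3b\,\partial_1-3b^2\delta$. The term $\theta\partial_1^2$ changes by $-2\theta(2\delta+1)(b\,\partial_1-b^2\delta)$. These cancel, since $2\theta(2\delta+1)=3$.

Now use the disk coordinate for the first $n$ points and its reciprocal for the last $n$. Keeping the names $z_j,y_j$, we have $\Xi=Fe^{2L/\beta}$ up to a constant, where $L=\log\det[(1-z_jy_k)^{-1}]$ and $F$ is formed from the function in the disk. With sums over $j\ge2$, put
$$
H=\sum(y_j-z_j^{-1}),\qquad Y=\sum(z_j^{-1}\partial_{z_j}-y_j^3\partial_{y_j}).
$$
At $z_1=y_1=0$, Cauchy's product formula gives
$$
\partial_1L=H,\qquad\partial_1^2L=\sum(y_j^2-z_j^{-2}),\qquad YL=-\frac{H^2}2+\frac12\sum(3z_j^{-2}+y_j^2).
$$
Substituting $F=\Xi e^{-2L/\beta}$ in \eqref{null}, with all $q_j=1$, yields
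$$
\Big(\theta\partial_1^2+Y-\delta\sum(z_j^{-2}+3y_j^2)\Big)\Xi=0
$$
whenever $z_1=0$ and $y=\bar z$. This is $\mathcal D_1\Xi=0$ in the present coordinates. By M\"obius invariance it holds whenever $y=\bar z$, and so everywhere by analyticity. The other equations follow by permuting the variables and by complex conjugation.
\end{proof}

We need one more computation, which is verified by differentiating. If $a_1=1$, then $P=\prod_{k<l}(\zeta_k-\zeta_l)^{2a_ka_l/\beta}$, in any number of variables, satisfies
\begin{equation}\label{coulomb}
\theta\partial_1^2P+\sum_{l\ne1}\Big(\frac{\partial_l}{\zeta_l-\zeta_1}-\frac{\delta(a_l)}{(\zeta_l-\zeta_1)^2}\Big)P=0,
\qquad\delta(a)=\frac{a^2+2a}\beta-\frac a2 .
\end{equation}
Note that $\delta(1)=\delta$ and $\delta(-2)=1$.

\begin{lemma}\label{unique}
Up to a constant factor, at most one holomorphic function $F(z,y)$ is symmetric in $z$ and in $y$, invariant under real translations, homogeneous of degree $-n\rho$, and satisfies the conclusion of Lemma \ref{bpz}.
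\end{lemma}

\begin{proof}
It suffices to show that such an $F$ is zero if it vanishes at the point where all $z_j=i$ and all $y_j=-i$. Put $\widetilde F=F\prod_{j,k}(z_j-y_k)^{-2/\beta}$. Up to a constant, $\Xi$ is $\widetilde F$ times the $2/\beta$ power of the Vandermonde determinants of $z$ and of $y$. By \eqref{coulomb}, the equation $\mathcal D_j\Xi=0$ for $j\le n$ becomes
$$
\Big[\theta\partial_{z_j}^2+\sum_{k\ne j}\frac{\partial_{z_j}-\partial_{z_k}}{z_j-z_k}+\sum_k\Big(\frac{\partial_{y_k}}{y_k-z_j}-\frac\delta{(y_k-z_j)^2}\Big)\Big]\widetilde F=0 .
$$
Suppose that $\widetilde F\not\equiv0$, and let $P$ be the homogeneous part of lowest degree in its Taylor series at the point above. It is annihilated by the sum of the first two terms in the bracket. Translation invariance and homogeneity give $(\sum\partial_{z_j}\pm\sum\partial_{y_j})P=0$, so $\sum\partial_{z_j}P=0$.

In the variables $z_j-i$, consider the Dunkl operators
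$$
\mathcal T_j=\partial_{z_j}+\frac1\theta\sum_{k\ne j}\frac{1-s_{jk}}{z_j-z_k},
$$
where $s_{jk}$ exchanges two variables. They commute, and since $\theta>0$, the form $(\bar Q(\mathcal T)Q)(0)$ is positive for every polynomial $Q\ne0$; see \citet{dunkl}. As $P$ is symmetric, our equations say that $\mathcal T_j^2P=0$ for all $j$ and $\sum_j\mathcal T_jP=0$. So every symmetric polynomial in $\mathcal T$ without constant term annihilates $P$. Applying positivity to each coefficient of $P$ as a polynomial in $y+i$, we see that $P$ does not depend on $z$. Likewise it does not depend on $y$. This is a contradiction, since its degree is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}(ii)]
Consider
\begin{equation}\label{half}
F_*(z,y)=\prod_{j,k}(z_j-y_k)^{4/\beta}\int_{\R^n}\frac{\prod_{j<k}|t_j-t_k|^{8/\beta}}{\prod_{j,k}(t_k-z_j)^{4/\beta}(t_k-y_j)^{4/\beta}}\,dt .
\end{equation}
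The integrand is $O(\prod_k(1+|t_k|)^{-8/\beta})$, locally uniformly in $(z,y)$, and $8/\beta>2$. So $F_*$ is holomorphic. It is symmetric, translation invariant, and homogeneous of degree $n(1-4/\beta)=-n\rho$. The integrand is nonnegative when $y=\bar z$, so $F_*\not\equiv0$.

The corresponding function $\Xi_*$ is the integral over $t$ of a product $P$ as in \eqref{coulomb}, with $a=1$ at each $\zeta_l$ and $a=-2$ at each $t_k$. Since $\delta(-2)=1$, \eqref{coulomb} says that
$$
\mathcal D_lP=-\sum_k\partial_{t_k}\frac P{t_k-\zeta_l},
$$
whose integral is zero. By Lemma \ref{unique}, $F$ is a multiple of $F_*$. Substituting $t_k=i(1+\omega_k)/(1-\omega_k)$ and returning to the disk gives \eqref{moments} up to a constant. Setting $z=w=0$ shows that the constant is $\ev|f(0)|^{2n}=M(n)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
{\bf(i)} By Stirling's formula, $M(n)^{1/(2n)}=O(n^{\rho/2})$. If $\beta\ge4/3$, then $\rho\le2$, so the real and imaginary parts of each $f(z)$ satisfy Carleman's condition. A law on $\R^k$ whose marginals are determined by their moments is determined by its mixed moments \citep{pet}.

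{\bf(ii)} For $\beta=2$, the integrand in \eqref{half} times $\prod_{k<l}(\zeta_k-\zeta_l)$ is, up to sign, the confluent Cauchy determinant with entries $(t_k-\zeta_l)^{-1}$ and $(t_k-\zeta_l)^{-2}$. By the formula of \citet{db}, its integral is a constant times the Pfaffian of the matrix
$$
\int_\R\frac{(\zeta_l-\zeta_k)\,dt}{(t-\zeta_k)^2(t-\zeta_l)^2}.
$$
These entries vanish for points in the same half-plane. For the pair $(z_j,y_k)$ they equal a constant times $(z_j-y_k)^{-2}$. So $F$ is proportional to $\det[(z_j-y_k)^{-2}]/\det[(z_j-y_k)^{-1}]$, which by Borchardt's identity is the permanent of $[(z_j-y_k)^{-1}]$. Also $M(n)=n!$. Thus $f_2$ has the moments of $f_\UU$, and (i) applies.

{\bf(iii)} Combine \eqref{joint} with Theorem \ref{main}(i) and Theorem \ref{exact}(i).
\end{proof}

\section{A screened gas on a closed surface}\label{s.gas}

We begin the proof of Proposition \ref{key} by defining the approximating gas and bounding it uniformly. From now on, constants $C$ may depend on $\beta$, on exponents, and on the points $x_j$. They never depend on the surface or on the parameter $m$ below.

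For $0<m\le1$, let $G_m$ be the Green function of $m-\Delta$ in $\UU$. We use the following standard properties. We have $0<G_m\le G\le G_m+C$ and $\int G_m\,d\sigma=1/m$. The hyperbolic gradient of $G_m$ is at most $C/d$ at distances $d\le1$, and at most $CG_m$ at distances $d\ge1$. As $m\to0$, $G_m\to G$ locally in $C^1$ off the diagonal.

Let $X=\Gamma\backslash\UU$ be a closed hyperbolic surface, with distance $d_X$. Its {\bf systole} is the length of its shortest closed geodesic. We identify objects on $X$ with their lifts to $\UU$. The Green function of $m-\Delta$ on $X$ is $G_X(z,w)=\sum_{\gamma\in\Gamma}G_m(z,\gamma w)$. If the systole is $s\ge10$, then all terms but the one with $\gamma w$ nearest to $z$ add up to at most $C\int_{d>s/2-1}G_m\,d\sigma$. So there is $s_0(m)\ge10/m$ such that this remainder is at most $m^2$ when $s\ge s_0(m)$. {\em We assume this throughout the section.}

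For a differential $v\,dz^k$ write $\|v\|=(1-|z|^2)^k|v|$. The remainder above has integral at most $1/m$, so its square has integral at most $m$. It follows that for $R\ge1$,
\begin{equation}\label{GX}
\|\partial G_X\|\le C\Big(1+\frac1{d_X}\Big),\qquad
\int_{d_X(z,w)>R}\|\partial G_X(z,w)\|^2\,d\sigma(w)\le C(e^{-R}+m),
\end{equation}
where the integral is over $X$. Averages of $G_X$ over unit balls are bounded by $C$.

Give the configuration $Z=\{w_1,\dots,w_N\}\subset X$ the weight
\begin{equation}\label{weight}
\frac1{N!}\exp\Big(\frac{2\theta\rho N}m-2\theta\sum_{j<k}G_X(w_j,w_k)\Big)\,d\sigma(w_1)\cdots d\sigma(w_N).
\end{equation}
Let $\ZZ(X)$ be the total weight, summed over $N\ge0$, and let $\ev_X$ refer to the normalized law. If $X$ has genus $g$, then
\begin{equation}\label{Zbound}
1\le\ZZ(X)\le e^{\lambda(g-1)},\qquad\lambda=e^{2\theta\rho/m}.
\end{equation}
The potential of the gas is
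\begin{equation}\label{um}
u=\frac\rho m-\sum_jG_X(\cdot,w_j),\qquad\Delta u=Z-\rho+mu .
\end{equation}
Directly from \eqref{weight},
\begin{equation}\label{gnzm}
\ev_X\sum_j\Phi(w_j,u)=\int_X\ev_X\Big[\Phi\big(w,u-G_X(\cdot,w)\big)e^{2\theta u(w)}\Big]d\sigma(w).
\end{equation}

The upper bounds use averaging over balls, in the spirit of \citet{thoma}.

\begin{lemma}\label{upper}
The $k$-point intensity of the gas with respect to $\sigma$ is at most $C^k$. For every $q>0$ and every ball $B$ of radius $2$, we have $\ev_X\sup_Be^{qu}\le C$.
\end{lemma}

\begin{proof}
For $R=1,2$ let $\Av_Rv(z)$ be the $\sigma$-average of $v$ over $B(z,R)$. Let $\phi$ be the radial solution of $\Delta\phi=m\phi$ with $\phi(0)=1$, and put $b_R=1/\Av_R\phi(0)$. Then $1\le1/b_R\le1+Cm$. The kernel $K_R=G_m-b_R\Av_RG_m$ is nonnegative, by the mean value inequality for supersolutions, and $K_R\ge G-C$. Summing over the lifted configuration gives
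\begin{equation}\label{mean}
u(z)+\sum_{w\in Z}K_R(z,w)\le b_R\Av_Ru(z)+C .
\end{equation}
By Jensen's inequality, for $q>0$,
\begin{equation}\label{mean2}
\exp\Big(qu(z)+q\sum_{w\in Z}K_1(z,w)\Big)\le C\big(1+\Av_1e^{qu}(z)\big).
\end{equation}

Fix points $y_1,\dots,y_k\in X$, not necessarily distinct, where $k\ge0$. Let $\ev'$ refer to the gas biased by $\exp(2\theta\sum_ju(y_j))$, and put $u'=u-\sum_jG_X(\cdot,y_j)$. Then \eqref{gnzm} and \eqref{mean2} hold for $\ev'$ and $u'$, with the same constants. The intensity of the biased gas is $n(z)=\ev'e^{2\theta u'(z)}$, and $n^*=\sup n\le\lambda$ is finite.

Fix $r<1$, depending only on $\beta$, so that $2\theta K_1\ge1$ at distances up to $2r$. Let $N$ be the number of points in a ball $B_r$ of radius $r$. By \eqref{gnzm} and \eqref{mean2},
$$
\ev'[Ne^{N-1}]=\int_{B_r}\ev'\big[e^{N+2\theta u'(z)}\big]d\sigma(z)\le C(1+n^*).
$$
By convexity, $\ev'N\le C+\log(1+n^*)$. A unit ball is covered by boundedly many balls of radius $r$, so \eqref{mean2} gives
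$$
n^*\le C(1+\sup\Av_1n)\le C\big(1+\log(1+n^*)\big).
$$
Hence $n^*\le C$, uniformly in $k$ and the $y_j$. The $(k+1)$-point intensity of the original gas at $(y_1,\dots,y_k,z)$ is its $k$-point intensity times $n(z)$. This proves the first claim.

Now take all $y_j=z$. Since $\Av_1u(z)\le\Av_1u'(z)+Ck$, \eqref{mean} and Jensen's inequality give
$$
\frac{\ev_Xe^{2\theta(k+1)u(z)}}{\ev_Xe^{2\theta ku(z)}}=\ev'e^{2\theta u(z)}\le C(1+e^{Ck}n^*).
$$
So $\ev_Xe^{qu(z)}\le C$ for each $q>0$. The supremum over $B$ is then bounded by \eqref{mean2}.
\end{proof}

The lower bounds hold on average over the surface. Put
$$
S(z)=1+\#(Z\cap B(z,1))+\Av_1|u|(z).
$$

\begin{lemma}\label{lower}
For every $k\ge1$, we have $\int_X\ev_XS^k\,d\sigma\le C\sigma(X)$.
\end{lemma}

\begin{proof}
Let $v=(\Av_1u)_-$. Since $\Av_1|u|\le2\Av_1u_++v$, by Lemma \ref{upper} it suffices to bound the moments of $v$. Averaging commutes with $\Delta$, and integration by parts shows that $\int_Xv^k\Delta(\Av_1u)\,d\sigma\ge0$. As $v^k\Av_1u\le0$, \eqref{um} gives
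$$
\rho\int_Xv^k\,d\sigma\le\sum_j\Av_1(v^k)(w_j).
$$
Adding a point increases $v$ by at most $C$. So by \eqref{gnzm},
\begin{equation}\label{vk}
\rho\int_X\ev_Xv^k\,d\sigma\le\int_X\ev_X\Big[e^{2\theta u(w)}\sup_{B(w,1)}(v+C)^k\Big]d\sigma(w).
\end{equation}
On $B(w,1)$ we have $v\le C\Av_2u_-(w)$. By \eqref{mean} with $R=2$,
$$
\Av_2u_-(w)\le C\Big(1+u_-(w)+\sup_{B(w,2)}u_+\Big).
$$
The function $e^{2\theta u}u_-^k$ is bounded. So by Lemma \ref{upper} the integrand on the right of \eqref{vk} is at most $C$.
\end{proof}

A {\bf frame} on $X$ is a unit tangent vector. It determines a covering map $\pi:\UU\to X$, which takes the positive real direction at $0$ to the frame. If the frame is uniformly distributed, then the lift of $u$ has a M\"obius invariant law.

Fix $x_j$ and $q_j$ as in Proposition \ref{key}, and define, using this lift,
\begin{gather}
\OO=\exp\sum_jq_ju(x_j),\qquad h=-\sum_jq_j\,\partial G_X(\cdot,x_j),\nonumber\\
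\tau=(\partial u)^2-\sum_{j=1}^N\big(\partial G_X(\cdot,w_j)\big)^2=\sum_{j\ne k}\partial G_X(\cdot,w_j)\,\partial G_X(\cdot,w_k).\label{tau}
\end{gather}

\begin{lemma}\label{ui}
With a uniform frame, for every $z\in\UU$ the variables $u(z)^2$, $\|\partial u(z)\|^{3/2}$ and $\|\tau(z)\|^{3/2}$ have expectation at most $C$. So does $\int_\UU\|h\,\partial u\|^{3/2}dz$.
\end{lemma}

\begin{proof}
By Lemma \ref{lower}, $S=S(z)$ has bounded moments of all orders. Remove from $u$ the terms of the points in $B(z,1)$. The remainder solves $(\Delta-m)v=-\rho$ in that ball and has $L^1$ norm at most $CS$ there. So its value and gradient at $z$ are at most $CS$.

Let $d_1\le d_2$ be the distances in $X$ from $z$ to the two nearest points, and let $R_j=1+1/d_j$. Then at $z$,
$$
|u|\le CS(1+\log R_1),\qquad\|\partial u\|\le CSR_1,\qquad\|\tau\|\le CS^2R_1R_2+Q,
$$
where $Q$ is the sum of $\|\partial G_X(z,w_j)\|^2$ over the points outside $B(z,1)$. Given the frame, Lemma \ref{upper} and \eqref{GX} bound the expectations of $(R_1R_2)^{7/4}$ and $Q^2$.

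Also by \eqref{GX}, the $\sigma$-integral of $\|h\|^{7/4}$ over each unit ball is bounded. Hence $\int_\UU\|h\|^{7/4}dz\le C$. Since $h$ depends only on $X$ and the frame, $\ev\int_\UU(\|h\|R_1)^{7/4}dz\le C$. All the claims now follow from H\"older's inequality.
\end{proof}

\section{Integration by parts on moduli space}\label{s.moduli}

Let $\mathcal F_g$ be the space of closed hyperbolic surfaces of genus $g$ with a frame. Let $\nu$ be the probability measure on $\mathcal F_g$ under which the surface follows the normalized Weil--Petersson volume and the frame is uniform. We use three known results.
\begin{itemize}
\item The tangent space to moduli space at $X$ is the space of harmonic Beltrami differentials, with the Weil--Petersson product $\int_XA\bar B\,d\sigma$. This metric is K\"ahler \citep{ahl}.
\item For each $s>0$, the surfaces of genus $g$ with systole at least $s$ form a compact set \citep{mum}.
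\item For each fixed $s$, the $\nu$-probability that the systole exceeds $s$ has a positive limit as $g\to\infty$ \citep{mp}.
\end{itemize}
Define
\begin{equation}\label{xi}
\mu_0=3(1-|z|^2)^2,\qquad\langle Q\rangle=\frac1\pi\int_\UU\mu_0\,Q\,dz,\qquad
\xi=\frac{1-(1-|z|^2)^3}z\,\partial-\bar z^3\,\db .
\end{equation}
For a framed surface $\Gamma\backslash\UU$, let $\mu=\sum_{\gamma\in\Gamma}(\mu_0\circ\gamma)\,\overline{\gamma'}/\gamma'$. This is a harmonic Beltrami differential on $X$. Since $\int\mu_0\,d\sigma=3$ is finite, $\mu\to\mu_0$ locally uniformly as the systole tends to infinity. The derivatives converge too, because $\mu/\mu_0$ is antiholomorphic. These limits, and those in the next lemma, are uniform in the genus and in the surface.

\begin{lemma}\label{field}
There is a smooth complex vector field $D$ on $\mathcal F_g$ with the following properties.
\begin{description}
\item{\bf(i)} To first order in $t\in\mathbb C$, moving by $tD+\bar t\bar D$ amounts to keeping the underlying surface and the measure $\sigma$ fixed, and changing the conformal structure by the Beltrami coefficient $t\mu$.
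\item{\bf(ii)} In this description, for fixed $x\in\UU$, the $\partial_t$-derivative of the point $\pi(x)$ is $-\xi_X(x)$. Here $\xi_X$ is a complex vector field on $\UU$ that tends to $\xi$ locally uniformly as the systole tends to infinity.
\item{\bf(iii)} The average of $|\dv_\nu D|$ over the frames of $X$ tends to $0$ as the systole tends to infinity.
\end{description}
\end{lemma}

\begin{proof}
We use the horizontal lifts of \citet{siu} and \citet{sch}, see also \citet{wol}, and include the short computations. Take local holomorphic coordinates $(z,t_1,\dots,t_{3g-3})$ on the universal curve over Teichm\"uller space. Write the metric of the fibers as a constant multiple of $e^\varphi|dz|^2$, where $\varphi_{z\bar z}=e^\varphi$. Put
$$
\eta_a=-e^{-\varphi}\varphi_{a\bar z},\qquad v_a=\partial_a+\eta_a\partial_z,\qquad A_a=\partial_{\bar z}\eta_a .
$$
Differentiating $\varphi_{z\bar z}=e^\varphi$ in $t_a$ gives
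\begin{equation}\label{area}
\partial_z\eta_a+\eta_a\varphi_z+\varphi_a=0 .
\end{equation}
So $v_a$ preserves the area form of the fibers. Applying $\partial_{\bar z}$ to \eqref{area} gives $\partial_z(e^\varphi A_a)=0$. Hence $A_a$ is the harmonic Beltrami differential that represents $\partial_a$.

Let $\vartheta$ be the argument of a frame in the coordinate $z$. Transport frames by the complex linear part of the differential of the flow. This lifts $v_a$ to $\tilde v_a=v_a+\frac1{2i}(\partial_z\eta_a)\partial_\vartheta$, which preserves $d\sigma\,d\vartheta$. The value of $A_a$ in the frame is $e^{-2i\vartheta}A_a$. With $g^{a\bar b}$ the inverse of the Weil--Petersson metric, define
$$
D=\sum_{a,b}g^{a\bar b}\,e^{2i\vartheta}\bar A_b\,\tilde v_a .
$$
The Beltrami differential of $D$ is the one whose product with any harmonic $A$ is the value of $A$ in the frame. Unfolding and the mean value property give $\int_XA\bar\mu\,d\sigma=\int_\UU A\mu_0\,d\sigma=A(0)$. So this differential is $\mu$, and (i) holds.

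For (ii), lift the identity map from $X$ to the deformed surface to a map $\psi_t$ of $\UU$, using the two covering maps. The new covering map is $\pi\circ\psi_t^{-1}$. So $\xi_X=a\partial+b\db$, where $a=\partial_t\psi_t$ and $b=\partial_t\bar\psi_t$ at $t=0$. By construction,
$$
\db a=\mu,\quad\partial b=0,\quad\dv_\sigma\xi_X=0,\quad a(0)=b(0)=0,\quad\partial a(0)=\db b(0).
$$
The first three equations prescribe the Lie derivative of the hyperbolic metric along $\xi_X$. Such an inhomogeneous Killing equation reduces to a linear ordinary differential equation along each ray from $0$, and the remaining conditions fix its initial data. So $\xi_X$ is unique and depends continuously on $\mu$ in $C^1_{\rm loc}$. Substitution shows that $\xi$ solves the system for $\mu_0$.

For (iii), choose K\"ahler normal coordinates at $X$. Then
$$
\dv_\nu D=\sum_a\tilde v_a(e^{2i\vartheta}\partial_z\bar\eta_a)=e^{2i\vartheta}\sum_a\partial_z(v_a\bar\eta_a).
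$$
Put $\chi_a=v_a\varphi_{\bar a}=\varphi_{a\bar a}-e^\varphi|\eta_a|^2$. This is a function on $X$, independent of the coordinate $z$. From \eqref{area} we get $v_a\bar\eta_a=-e^{-\varphi}\partial_z\chi_a$. Apply $v_a$ to the complex conjugate of \eqref{area} and use $v_a\varphi_{\bar z}=0$. This gives $\chi_a-e^{-\varphi}\partial_z\partial_{\bar z}\chi_a=|A_a|^2$. So $\chi=\sum_a\chi_a$ satisfies
$$
|\dv_\nu D|=|\partial_z(e^{-\varphi}\partial_z\chi)|,\qquad(1-\Delta/2)\chi=\sum_a|A_a|^2 .
$$
At the base point of any frame, $\sum_a|A_a|^2=\mu(0)$, which tends to $3$ uniformly. By the maximum principle, $\chi\to3$ uniformly. By interior elliptic estimates, the Hessian of $\chi$ tends to $0$ in $L^2$ on unit balls, uniformly. This proves (iii).
\end{proof}

We now choose the surface. Its law is weighted by the partition function of the gas, so that no derivative of $\log\ZZ$ appears when we integrate by parts. Put
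\begin{equation}\label{W}
\WW=\sum_jq_j\,(\xi_Xu)(x_j)+\langle\theta\tau+h\,\partial u\rangle .
\end{equation}

\begin{proposition}\label{ward}
For each $0<m\le1$ there is a random closed surface $X$, with systole at least $s_0(m)$, such that the following holds. Choose a uniform frame and sample the gas \eqref{weight} on $X$. Then for every choice of the $x_j$ and $q_j$, we have $\ev[\OO\,\WW]\to0$ as $m\to0$.
\end{proposition}

\begin{proof}
{\bf Step 1. The law of the surface.}
Fix a smooth nondecreasing function $\omega$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let $\Omega_s(X)=\prod_\gamma\omega(\ell_\gamma/s)$, where $\gamma$ runs over primitive closed geodesics and $\ell_\gamma$ is the length. Locally only finitely many factors differ from $1$. So $\Omega_s$ is smooth, and its support is compact. Put $N(s)=\int\Omega_s\ZZ\,d\nu$.

Let $s_0=s_0(m)$ and $s_1=s_0e^{(\lambda+1)/m}$. Choose $g$ so large that the systole exceeds $2s_1$ with $\nu$-probability at least $e^{-(g-1)}$. By \eqref{Zbound},
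$$
\log N(s_0)-\log N(s_1)\le(\lambda+1)(g-1).
$$
By the mean value theorem in the variable $\log s$, there is $s\in[s_0,s_1]$ with
\begin{equation}\label{pigeon}
\int\sum_\gamma\ell_\gamma\frac{\partial\Omega_s}{\partial\ell_\gamma}\,\ZZ\,d\nu=-sN'(s)\le m\,(g-1)\,N(s).
\end{equation}
Every term of the sum is nonnegative. We let the framed surface have the law $\Omega_s\ZZ\,d\nu/N(s)$.

\medskip
\noindent{\bf Step 2. The cutoff term is small.}
By Lemma \ref{field}(i) and the first variation of length, $|D\ell_\gamma|\le\int_\gamma|\mu|$. At a fixed point of $X$, the average of $|\mu|$ over all frames is at most $\sigma(X)^{-1}\int_\UU\mu_0\,d\sigma=3/(g-1)$. So \eqref{pigeon} gives
\begin{equation}\label{cutoff}
\int|D\Omega_s|\,\ZZ\,d\nu\le3m\,N(s).
\end{equation}

\medskip
\noindent{\bf Step 3. Differentiating the gas.}
Under the deformation of Lemma \ref{field}(i), the $\partial_t$-derivative of the Dirichlet form $-\int_Xv_1\Delta v_2\,d\sigma$ is
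$$
-\frac1\pi\int_X\mu\,\partial v_1\,\partial v_2\,dz=-\langle\partial v_1\,\partial v_2\rangle .
$$
The mass term does not change. By the resolvent identity, for distinct $w,w'\in X$,
$$
\partial_tG_X(w,w')=\langle\partial G_X(\cdot,w)\,\partial G_X(\cdot,w')\rangle .
$$
So the logarithm of the weight \eqref{weight} has derivative $-\theta\langle\tau\rangle$. By Lemma \ref{field}(ii), $u(x_j)$ has derivative $\langle\partial G_X(\cdot,x_j)\,\partial u\rangle-\xi_Xu(x_j)$. Therefore
$$
D(\ZZ\,\ev_X\OO)=-\ZZ\,\ev_X[\OO\,\WW].
$$
To justify differentiation under the integral, note that $\partial_tG_X=O(1+G_X)$, locally uniformly in $\mathcal F_g$. So the factors $e^{-2\theta G_X}$ and $e^{-q_jG_X}$ have bounded $t$-derivatives, and the latter also have bounded gradients since $q_j\ge1$. All these factors are at most $1$, and there are $O(N^2)$ of them in the term with $N$ points. By dominated convergence, $\ZZ\,\ev_X\OO$ is a $C^1$ function on $\mathcal F_g$.

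The divergence theorem, applied to $\Omega_s\ZZ\,\ev_X\OO$, now gives
$$
N(s)\,\ev[\OO\,\WW]=\int(D\Omega_s+\Omega_s\dv_\nu D)\,\ZZ\,\ev_X\OO\;d\nu .
$$
By Lemma \ref{upper}, $\ev_X\OO\le C$ on the support of $\Omega_s$. The claim follows from \eqref{cutoff} and Lemma \ref{field}(iii).
\end{proof}

\section{Proof of the null-vector equation}\label{s.limit}

\begin{proof}[Proof of Proposition \ref{key}]
{\bf Step 1. The limit.}
Let $u_m$ be the lift to $\UU$ of the potential of the gas in Proposition \ref{ward}. Its law is M\"obius invariant. By Lemma \ref{ui} and the compactness of the Sobolev embedding, these laws are tight in $L^1_{\rm loc}(\UU)$. Choose a sequence $m\to0$ and a coupling along which $u_m\to u$ a.s.

By \eqref{um}, the configurations converge vaguely to a configuration $Z$, and $\Delta u=Z-\rho$. Away from $Z$ the potentials converge in $C^1_{\rm loc}$. The bounds of Lemmas \ref{upper} and \ref{ui} pass to the limit by Fatou's lemma. In particular $Z$ is simple, and it a.s.\ avoids any given point. Since $G_X\to G$ locally, \eqref{gnzm} passes to the limit for bounded continuous $\Phi$ with compact support in $w$. Thus \eqref{gnzu} holds with $\pi c=1$.

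The function $f$ associated with $u$ by \eqref{udef} therefore has all the required properties, except possibly \eqref{null}. Put
$$
\psi=\frac{f'}f,\qquad\psi_w=\frac{T_w'}{T_w}=\frac1{z-w}+\frac{\bar w}{1-\bar wz},\qquad k=\frac{\bar z}{1-|z|^2}.
$$
The limits of $\partial u_m$ and of the differentials in \eqref{tau} are
$$
\partial u=\psi-\rho k,\qquad h=\sum_jq_j\psi_{x_j},\qquad\tau=(\psi-\rho k)^2-\sum_{w\in Z}\psi_w^2 .
$$
The series defines a meromorphic function, because $\ev\sum_{w\in Z}(1-|w|)^2<\infty$. At each fixed $z$ other than the $x_j$, the convergence holds in probability. For $\tau$ this uses \eqref{GX} and Lemma \ref{upper}, which show that the points at distance more than $R$ contribute $O(e^{-R}+m)$ in expectation. Now $\OO$ has bounded moments of all orders, so Lemma \ref{ui} gives uniform integrability on the product of the probability space with $(\UU,dz)$. We conclude from Proposition \ref{ward} that
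\begin{equation}\label{wardlim}
\ev[\OO\,\WW]=0,\qquad\WW=\sum_jq_j\,\xi u(x_j)+\langle\theta\tau+h\,\partial u\rangle .
\end{equation}
After dropping a deterministic factor, we may take $\OO=\prod_j|f(x_j)|^{2q_j}$.

\medskip
\noindent{\bf Step 2. Residues.}
Let $Q$ be meromorphic with simple poles. Its average over $|z|=r$ is the sum of the residues of $Q/z$ inside that circle. Integrating in $r$ gives
\begin{align*}
\langle Q\rangle&=\sum_w(1-|w|^2)^3\,\Res_w\frac Qz,\\
\langle kQ\rangle&=\frac12\sum_w(1-|w|^2)^2(1+2|w|^2)\,\Res_w\frac Q{z^2},
\end{align*}
whenever both sides converge absolutely. For the functions below, the integrals do so by the bounds used in Step 1, and the sums are treated in Step 3. In particular, $\langle k\psi_x\rangle=-\bar x^2(1-|x|^2)$. Also $\langle k^2\rangle=0$.

Write $V(w)=(1-|w|^2)^3/w$ and $U(w)=(1-|w|^2)^2/w^2$, and note that $U(w)=\psi_w(0)^2$. Recall that $x_1=0$ and $q_1=1$. Then
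\begin{align*}
\Big\langle\psi^2-\sum_{w\in Z}\psi_w^2\Big\rangle&=\psi(0)^2+\sum_{w\in Z}\big[2V(w)(\psi-\psi_w)(w)-U(w)\big],\\
2\langle k\psi\rangle&=\psi'(0)+\sum_{w\in Z}(1+2|w|^2)\,U(w),\\
\langle h\psi\rangle&=\psi'(0)+\sum_{j\ge2}q_j\Big[\Big(\bar x_j-\frac1{x_j}\Big)\psi(0)+V(x_j)\psi(x_j)\Big]+\sum_{w\in Z}V(w)h(w).
\end{align*}
From \eqref{xi} we have $\xi u(0)=0$ and, for $x\ne0$,
$$
\xi u(x)=\Big(\frac1x-V(x)\Big)\psi(x)-\bar x^3\,\overline{\psi(x)}-\rho\,\bar x^2(3-|x|^2).
$$
Adding these up and using $\theta\rho=1-\theta$, we obtain $\WW=\WW_0+\WW_1$, where
\begin{align*}
\WW_0&=\theta\,\frac{f''(0)}{f(0)}+\sum_{j\ge2}q_j\Big[\Big(\bar x_j-\frac1{x_j}\Big)\psi(0)+\frac{\psi(x_j)}{x_j}-\bar x_j^3\,\overline{\psi(x_j)}-2\rho\bar x_j^2\Big],\\
\WW_1&=\sum_{w\in Z}\Big[V(w)\big(2\theta(\psi-\psi_w)(w)+h(w)\big)-\big(1+(2-2\theta)|w|^2\big)U(w)\Big].
\end{align*}
The moment bounds and Cauchy's estimates allow differentiation under the expectation. They show that $\ev[\OO\,\WW_0]$ is the left side of \eqref{null}. By \eqref{wardlim}, it remains to prove that $\ev[\OO\,\WW_1]=0$.

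\medskip
\noindent{\bf Step 3. The sum over the zeros is a total derivative.}
Replacing $f$ by $T_w\cdot f$ multiplies $\OO$ by $\prod_j|T_{x_j}(w)|^{2q_j}$, and it turns $(\psi-\psi_w)(w)$ into $\psi(w)$. Define
$$
R(w)=\ev\big[\OO\,|f(w)|^\beta\big]\prod_j|T_{x_j}(w)|^{2q_j}.
$$
We have $\partial|f|^\beta=2\theta\psi|f|^\beta$, and the logarithmic $\partial$-derivative of the product is $h$. So \eqref{gnz} gives
$$
\ev[\OO\,\WW_1]=c\int_\UU\Big[V\,\partial R-\big(1+(2-2\theta)|w|^2\big)U\,R\Big]\frac{dw}{(1-|w|^2)^{2\theta}} .
$$
The same calculation, with each term replaced by its absolute value, proves absolute convergence here and in Step 2. Indeed, near $0$ the product contains the factor $|w|^2$. Near the unit circle, M\"obius invariance, Lemma \ref{ui} and H\"older's inequality give
\begin{gather*}
\ev\big[\OO|f(w)|^\beta\big]\le C(1-|w|)^{2\theta-2},\\
\ev\big[\OO|f(w)|^\beta|\psi(w)|\big]\le C(1-|w|)^{2\theta-3},
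\end{gather*}
so every term of the integrand is bounded there.

Finally, for $w\ne0$,
$$
\partial\big[V(1-|w|^2)^{-2\theta}\big]=-\big(1+(2-2\theta)|w|^2\big)\,U\,(1-|w|^2)^{-2\theta}.
$$
The integrand is therefore the $\partial$-derivative of $VR\,(1-|w|^2)^{-2\theta}$. This function is $O(|w|)$ at the origin and $O(1-|w|)$ at the unit circle. Hence the integral vanishes, and \eqref{null} follows.
\end{proof}

\end{document}
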